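\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Thm}{Theorem}
\newtheorem{Cor}{Corollary}
\newtheorem{Prop}{Proposition}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathcal C}
\newcommand{\cl}{\mathrm{cl}}

\title{\bf The closed orientable $3$-manifolds which carry expansive homeomorphisms, and rigidity on the $3$-torus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $M$ be a closed connected orientable $3$-manifold and $f:M\to M$ an expansive homeomorphism. The topology of $M$ has been determined under additional hypotheses on $f$, involving smoothness or hyperbolic periodic points. We prove, with no such hypothesis, that either $M$ is the torus $\T^3$ and $f$ is conjugate to a hyperbolic automorphism, or $M$ is a connected sum of at least two copies of $\T^3$ and some copies of $S^1\times S^2$. Conversely, all these manifolds occur. The proof rests on a study, in degrees one and two, of the Conley index of the orbits of $f$.
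\end{abstract}

\section{Introduction.}

Let $M$ be a closed connected manifold. A homeomorphism $f$ of $M$ is \emph{expansive} if there is $c>0$ such that $d(f^nx,f^ny)\le c$ for all $n\in\Z$ implies $x=y$. Hiraide \cite{H1} and Lewowicz \cite{Le} showed that on an orientable surface such a map is conjugate to a hyperbolic automorphism of the torus or to a pseudo-Anosov map.

Assume from now on that $M$ is orientable of dimension $3$. Vieitez proved that $f$ is conjugate to a hyperbolic automorphism of $\T^3$ if its topologically hyperbolic periodic points are dense (\cite{V1}, see also \cite{ABP}), or if it is a $C^{1+\theta}$ diffeomorphism without wandering points \cite{V2}. There are other examples: Franks and Robinson \cite{FR} constructed a quasi-Anosov, that is $C^1$-robustly expansive, diffeomorphism of $\T^3\#\T^3$. Quasi-Anosov diffeomorphisms satisfy Axiom A and are well understood. On $\T^3$ they are Anosov \cite{RUV}, and the orientable $3$-manifolds which carry them are connected sums of tori and copies of $S^1\times S^2$ \cite{FH}.

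Which manifolds occur if $f$ is only assumed to be expansive? Local stable sets may then fail to be locally connected, as shown by Artigue \cite{Ar}, who records that the question is open even for the sphere. We give the complete answer.

\begin{Thm}
Let $f$ be an expansive homeomorphism of a closed connected orientable $3$-manifold $M$. Then either
\begin{itemize}
\item[i)] $M=\T^3$ and $f$ is conjugate to a hyperbolic automorphism, or
\item[ii)] $M$ is the connected sum of $k\ge2$ copies of $\T^3$ and $l\ge0$ copies of $S^1\times S^2$.
\end{itemize}
\end{Thm}

In particular every expansive homeomorphism of $\T^3$ is conjugate to a linear one. There is no expansive homeomorphism on $S^3$, on $\T^3\#(S^1\times S^2)$, or on $\T^3\#\T^3\#Y$ when $Y$ is a lens space, the Poincar\'e sphere or a hyperbolic manifold.

Our starting point is an idea of Le Calvez, Ruiz del Portal and Salazar \cite{LRS}, developed in \cite{HLR}. In dimension $3$, the Conley index of a point which is neither an attractor nor a repeller lives in degrees $1$ and $2$. Degree $1$ is under control because small loops are contractible (in \cite{LRS}, through Manning's entropy inequality), and the two degrees are exchanged when $f$ is replaced by $f^{-1}$. Moreover a nonzero index in degree $2$ makes the unstable set separate locally.

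We apply this to all the orbits of an expansive map at once. The orbits with nonzero index turn out to be governed by two laminations of codimension one. The remaining orbits may be wild, but Smith theory shows that they contribute nothing to the fundamental group. The outcome is the following statement, from which Theorem 1 will be deduced.

\begin{Thm}
Under the hypotheses of Theorem 1, there are compact sets $\Lambda^u,\Lambda^s$ and open sets $U^+,U^-$ in $M$ such that:
\begin{itemize}
\item[a)] the set $F=(\Lambda^u\setminus U^+)\cup(\Lambda^s\setminus U^-)$ is finite;
\item[b)] every loop in $U^+$ or in $U^-$ is freely homotopic into a summand $\T^3$ of the prime decomposition of $M$;
\item[c)] every component of $M\setminus(\Lambda^s\cup F)$ meets $U^+$, and every loop in it is freely homotopic in $M$ to a loop in $U^+$; the same holds for $\Lambda^u$ and $U^-$;
\item[d)] if $\Lambda^u$ or $\Lambda^s$ is empty, then $M=\T^3$ and $f$ is conjugate to a hyperbolic automorphism; otherwise $M$ has at least two summands $\T^3$.
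\end{itemize}
\end{Thm}

We fix a Riemannian metric on $M$ and write $B(x,\rho)$ for open balls and $\cl$ for closure. Each definition or statement about unstable objects has a stable counterpart, obtained by applying it to $f^{-1}$.

\subsection{Stable and unstable sets}

Write $x\sim_uy$ if $d(f^{-n}x,f^{-n}y)\le c$ for all $n\geq 0$, and $x\sim_sy$ if the same holds for the forward iterates. These relations are closed, and they hold together only when $x=y$. A set is \emph{unstable} if any two of its points are related by $\sim_u$. By compactness, ${\rm diam}\,f^{-n}(W)\to0$ uniformly over all unstable sets $W$. We fix $r\in(0,c)$ so small that the following hold.

\begin{itemize}
\item[(E1)] Balls of radius at most $10r$ are strongly convex. If $x\sim_uy$ and $d(x,y)\le20r$, then $d(f^{-n}x,f^{-n}y)<c/2$ for all $n\ge0$, and likewise for $\sim_s$. So $\sim_u$ and $\sim_s$ are equivalence relations on such balls.
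\item[(E2)] For $\rho\le r$, every $x$ is joined to $\partial B(x,\rho)$ in $\cl\,B(x,\rho)$ by a stable continuum and by an unstable continuum (\cite{H1}, \cite{Le}). In particular stable and unstable sets are nowhere dense.
\end{itemize}
Compactness gives the first of the next two facts, and the pigeonhole principle gives the second.
\begin{itemize}
\item[(E3)] For every $\rho>0$ there is $\eta>0$ such that two points $z\sim_sz'$ lying within $\eta$ of the same unstable set satisfy $d(z,z')<\rho$.
\item[(E4)] Given $k$ unstable sets and a positive power $g$ of $f$, at most $k$ points have all their forward $g$-iterates in the union of these sets.
\end{itemize}

Put $W^u(x,\rho)=\{y\in B(x,\rho):y\sim_ux\}$. Let $R^u$ be the set of pairs of points with asymptotic backward orbits. It is the increasing union of the compact sets $R_n=(f\times f)^n\{x\sim_uy\}$, and we give it the direct limit topology. By (E1), the set $\{x\sim_uy,\ d(x,y)<10r\}$ is open in every $R_n$. Its iterates cover $R^u$, so $R^u$ is locally compact and embeds locally in $M\times M$.

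The fibre $W^u(x)$ of $R^u$ over $x$, with this topology, is the \emph{unstable class} of $x$. The sets $W^u(x,\rho)$, $\rho\leq 10r$, are open in it, and each of its compact subsets is sent into $W^u(f^{-n}x,\rho)$ by $f^{-n}$ for $n$ large. When $x$ is fixed, $H^*_c(W^u(x))$ is the cohomological Conley index of $\{x\}$ (compare \cite[\S2.4]{LRS}). We use this group for arbitrary $x$.

\subsection{Cohomology with compact supports}

We write $H_c^*$ for \v Cech cohomology with compact supports. Coefficients are in $\Z/2$ unless indicated. The following facts can be found in \cite{Br}.

\begin{itemize}
\item[(H1)] If $Z$ is closed in a $3$-manifold $\Omega$, then $H^i_c(Z)\cong H_{3-i}(\Omega,\Omega\setminus Z)$. For a proper closed subset $Z$ of an open ball $B$, this gives $H^i_c(Z)\cong\widetilde H_{2-i}(B\setminus Z)$, naturally under inclusions of balls.
\item[(H2)] A closed nowhere dense subset of a $3$-manifold has dimension at most $2$. For a locally compact space of dimension at most $2$, the group $H^3_c$ vanishes. Hence restriction to a closed subset is onto in degree $2$, and $H^2_c$ is generated by the classes coming from the members of any open cover.
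\item[(H3)] Let $R$ be locally compact of finite dimension, with a continuous map to a locally compact space all of whose fibres have $H^*_c=0$. Then $H^*_c(R)=0$, by the Leray spectral sequence. By Smith theory \cite[\S II.19]{Br}, the fixed set of any involution of $R$ also has $H^*_c=0$.
\item[(H4)] A second countable homology $2$-manifold is a surface (Wilder; see \cite[\S V.16]{Br}).
\end{itemize}

\subsection{Smale spaces}

A \emph{Smale space} is an expansive homeomorphism $g$ of a compact metric space $X$ such that, for every $\varepsilon>0$, the $\varepsilon$-stable set of $\xi$ meets the $\varepsilon$-unstable set of $\xi'$ whenever $\xi$ and $\xi'$ are close enough (\cite{Om}, \cite[Ch.~7]{Ru}, \cite{AH}). Every point has product neighbourhoods $V\times K$, called \emph{boxes}, where $V$ lies in its local unstable set and $K$ in its local stable set. We call the global unstable sets of $X$ \emph{leaves}.

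The nonwandering set is a finite union of basic sets, which become mixing when $g$ is replaced by a power. At least one of them is an \emph{attractor}, that is, a union of leaves. In a mixing Smale space every leaf is dense. A nonempty closed invariant union of leaves is itself a Smale space, so it contains an attractor of $X$.

An infinite mixing Smale space has an ergodic measure of full support. Its stable sets carry locally finite nonatomic measures $\mu$ of full support, which are invariant under holonomy along leaves and satisfy $\mu(gE)=\lambda^{-1}\mu(E)$ for some $\lambda>1$ (\cite{RS}, \cite{Ru}).

\medskip
To complete the classification, we will observe that the list in Theorem 1 cannot be shortened.

\begin{Thm}
For all $k\ge2$ and $l\ge0$, the connected sum of $k$ copies of $\T^3$ and $l$ copies of $S^1\times S^2$ carries an expansive diffeomorphism.
\end{Thm}

Section 2 contains the proofs of Theorems 2 and 1. Section 3 contains the proof of Theorem 3 and some remarks.

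\section{Proof of the Main Theorem.}

\subsection{Cuts and walls}

Let $W$ be a relatively closed unstable subset of an open set $B$, and let $\chi:B\setminus W\to\{\pm1\}$ be locally constant. The \emph{jump set} $P\subset W$ of $\chi$ consists of the points near which $\chi$ takes both values; $\chi$ extends continuously to $B\setminus P$. If $B$ is a ball of radius at most $r$ and $P\neq\emptyset$, the pair $\sigma=(O^-,O^+)$ of level sets of the extension is a \emph{cut} of $B$. The sets $O^\pm$ are its \emph{sides} and $P$ is its \emph{wall}. We will often use two remarks.

\begin{itemize}
\item[(W1)] If $D'\subset D\subset B$ are balls around a point of a wall $P$, then $H^2_c(P\cap D')\to H^2_c(P\cap D)$ is nonzero, by (H1). If $x$ lies on the wall of no cut of $B(x,\rho)$, then some ball $B(x,\varepsilon)$ meets only one component of $B(x,\rho)\setminus W^u(x,\rho)$, since otherwise these components could be split into two families accumulating at $x$. In that case $H^2_c(W^u(x,\varepsilon))\to H^2_c(W^u(x,\rho))$ is zero.
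\item[(W2)] Let $Q$ be closed in a simply connected open set $B$, and suppose that it is the jump set of a function $\chi$ on $V\setminus Q$, where $V\supset Q$ is open. Then there is a locally constant function on $B\setminus Q$, unique up to sign, which equals $\chi$ or $-\chi$ near each point of $Q$. Indeed, gluing the trivial double covers of $V$ and $B\setminus Q$ by $\chi$ gives a double cover of $B$, which must be trivial.
\end{itemize}

The next result says that stable sets cross every thin region bounded by unstable sets.

\begin{Prop}\label{cross}
Let $\rho\le r$, let $\eta$ be given by {\rm(E3)}, and put $B=B(p,3\rho)$. Let $P,P'$ be compact unstable sets, $P'$ possibly empty. Let $T\subset B$ be an open set lying within $\eta$ of $P$, whose frontier $\Sigma$ in $B$ is contained in $P\cup P'$. If $p\in P\setminus P'$ is adherent to both $T$ and $B\setminus\cl\,T$, then $p\sim_sp'$ for some $p'\in P'$ with $d(p,p')<\rho$.
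\end{Prop}

\begin{proof}
By (E3), points of $T\cup\Sigma$ related by $\sim_s$ are at distance less than $\rho$. So for $z\in(T\cup\Sigma)\cap B(p,2\rho)$, the stable continuum given by (E2) leaves $T\cup \Sigma$, and $z$ is related by $\sim_s$ to a point of $\Sigma$.

Suppose that no point of $\Sigma\cap P'$ is related to $p$ by $\sim_s$. Choose a small ball $D$ around $p$, disjoint from $P'$, such that the same is true for every point of $V=\Sigma\cap D$. Let $Z$ be the set of $z\in T\cup\Sigma$ such that $z\sim_s\pi(z)$ for some $\pi(z)\in V$. Since $V\subset P$, the point $\pi(z)$ is unique. We have $Z\subset B(p,2\rho)$, and $\pi:Z\to V$ is a proper continuous retraction because $\sim_s$ is closed.

If $q\in\Sigma$ and $q\sim_sv\in V$, then $q\notin P'$, so $q\in P$ and $q=v$. Hence $Z\cap\Sigma=V$. It also follows that $Z$ is open in $T\cup\Sigma$. Indeed, if $z_k\to z\in Z$ and $z_k\sim_sq_k\in\Sigma$, then every limit point of $(q_k)$ equals $\pi(z)$, so $q_k\in V$ for $k$ large. Therefore $G=Z\setminus V$ is open in $M$. As $V$ is a proper retract of $Z$, the coboundary $\delta:H^2_c(V)\to H^3_c(G)$ is zero.

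Now take a ball $D'\subset D$ around $p$ with $D'\cap\cl\,T\subset Z$. The set $D'\setminus V$ has a component $O\subset T$ and a component $O'$ disjoint from $T$. In the exact sequence
\[H^2_c(V\cap D')\to H^3_c(D'\setminus V)\to H^3_c(D')=\Z/2,\]
the sum $[O]+[O']$ of the corresponding generators is the image of a class $a$. By naturality, $\delta$ sends the extension of $a$ to $V$ to the image of $[O]$ in $H^3_c(G)$. This image is not zero, a contradiction.
\end{proof}

Let $\C$ be the set of pairs $(x,\sigma)$, where $\sigma$ is a cut of $B(x,r)$ whose wall contains $x$. We describe $\sigma$ by the $1$-Lipschitz function $s_\sigma=d(\cdot,M\setminus O^+)-d(\cdot,M\setminus O^-)$, and give $\C$ the metric induced by $M\times C^0(M)$.

\begin{Prop}\label{cuts}
\begin{itemize}
\item[a)] For every $\rho\leq r$ there is $\eta>0$ with this property. If $B(y,\rho)$ lies in the domain of a cut whose wall $P$ meets $B(y,\rho/2)$, then every component of $B(y,\rho)\setminus P$ which meets $B(y,\rho/2)$ contains a ball of radius $\eta$.
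\item[b)] Walls are locally connected.
\item[c)] The space $\C$ is compact.
\item[d)] If $(x,\sigma),(x',\sigma')\in\C$ are close enough, with walls $P,P'$, then every $p\in P\cap B(x,r/2)$ is related by $\sim_s$ to a unique $p'\in P'$. The distance $d(p,p')$ tends uniformly to $0$ with the distance in $\C$.
\end{itemize}
\end{Prop}

\begin{proof}
a) Let $T$ be such a component. The ball $B(y,\rho/2)$ meets both sides, so it contains a point $p$ of the frontier of $\cl\,T$. By Proposition \ref{cross} with $P'=\emptyset$, some point of $T\cap B(p,\rho/4)$ is at a definite distance from $P$.

b) Split $P\cap B(y,\rho)$ into $m$ relatively open and closed sets meeting $B(y,\rho/2)$. By (W2) each is a wall. The resulting cuts induce different signs on the components considered in a), which are finite in number. So $m$ is bounded. Thus the quasicomponents of open subsets of $P$ are open, which gives local connectedness.

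c) Let $(x,s)$ be a limit of pairs $(x_k,s_{\sigma_k})$. The zeros of $s$ in $B(x,r)$ are exactly the limits there of points of the walls, so they form an unstable set. By a), $s$ takes both signs near each of them. So $s$ comes from a cut, and Ascoli's theorem concludes.

d) If $p\notin P'$, apply Proposition \ref{cross} near $p$ to $T=\{s_\sigma s_{\sigma'}<0\}$, on which $|s_\sigma|\le\|s_\sigma-s_{\sigma'}\|$.
\end{proof}

We call $p\mapsto p'$ the \emph{stable holonomy}. It is continuous and, by symmetry, it is a homeomorphism between neighbourhoods of the centres in the two walls.

\subsection{The Smale space of cuts}

Let $\sigma$ be a cut of $B(x,\rho)$ whose wall $P$ contains $x$. Take $n$ so large that $f^{-n}$ sends all unstable sets to sets of diameter less than $\rho/5$. Then
\[Q=f^n(P)\cap W^u(f^nx,r)\]
is closed in $B(f^nx,r)$ and open in $f^n(P)$. By (W2), $Q$ is the wall of a unique cut $f^n_\sharp\sigma$ of $B(f^nx,r)$ which agrees with $f^n\sigma$ near $f^nx$, and agrees with it up to sign near every point of $Q$. By (E1), there is $\delta>0$, depending only on $n$, such that the points of $f^n(P)$ within $\delta$ of $Q$ are related to $f^nx$ by $\sim_u$. So these agreements hold on neighbourhoods whose size does not depend on $\sigma$. They pass to limits, and $f^n_\sharp$ is continuous.

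Fix a power $g$ of $f$, preserving orientation, for which this applies with $\rho=r/2$. Let $X$ be the inverse limit of $g_\sharp:\C\to\C$, that is, the compact space of sequences $\xi=(g^nx,\sigma_n)_{n\in\Z}$ with $\sigma_{n+1}=g_\sharp\sigma_n$. We denote the shift of $X$ by $g$ too. We write $b\xi=x$, and $P(\xi)$, $O^\pm(\xi)$, $s_\xi$ for the wall, the sides and the function of $\sigma_0$. Exchanging the sides defines an involution $\iota$ of $X$. The space $X$ does not change when $g$ is replaced by a power, which we will do freely. Define
\[\Lambda^u=b(X).\]
Pushing cuts forward and using compactness, we get the following criterion.

\begin{itemize}
\item[$(*)$] A point $x$ is in $\Lambda^u$ if and only if, for some $\rho>0$ and all $n\ge0$, the point $g^{-n}x$ lies on the wall of a cut of $B(g^{-n}x,\rho)$. One can then take $\rho=r$.
\end{itemize}
In particular $P(\xi)\subset\Lambda^u$ for all $\xi\in X$.

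For $y\in P(\xi)$ close to $b\xi$, restrict each $\sigma_{-n}$, $n\geq0$, to $B(g^{-n}y,r/2)$ and push forward. This gives a point $\xi_y\in X$ over $y$, whose cut agrees with that of $\xi$ on their common domain. It depends continuously on $(\xi,y)$ and lies in the local unstable set of $\xi$.

\begin{Prop}\label{smale}
The system $(X,g)$ is a Smale space. Two close points $\xi,\xi'$ lie in the same local stable set if and only if $b\xi\sim_sb\xi'$. The map $b$ sends the leaf of $\xi$ homeomorphically onto a closed subset of $W^u(b\xi)$, whose trace on $W^u(b\xi,r)$ is $P(\xi)$.
\end{Prop}

\begin{proof}
Consider two elements of $\C$ with the same centre $x$, at distance at most a small constant $\delta_0$. Both walls lie in $W^u(x,r)$, so the stable holonomy is the identity and the walls agree in $B(x,r/2)$. By Proposition \ref{cuts} a), the cuts agree in $B(x,r/4)$. Hence they have the same image under $g_\sharp$. Since $g$ is expansive on $M$, it follows that it is expansive on $X$.

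By compactness it also follows that two elements of $\C$ at distance at most $\delta_0$ have arbitrarily close images if their centres are close enough. By induction, if $\xi,\xi'$ are close and $b\xi\sim_sb\xi'$, then their forward orbits stay close.

For arbitrary close points $\xi,\xi'$, Proposition \ref{cuts} d) gives $y\in P(\xi')$ with $y\sim_sb\xi$. Then $\xi'_y$ lies in the local stable set of $\xi$ and in the local unstable set of $\xi'$. So $X$ is a Smale space, and by expansiveness the local unstable set of $\xi'$ consists of points $\xi'_y$. The last assertion follows from this and from the definition of $g_\sharp$.
\end{proof}

We assume from now on that the basic sets of $X$ are mixing. The image under $b$ of an attractor contains a wall, so it is infinite.

\subsection{Attractors and the open set $U^+$}

Let $A$ be an attractor of $X$; stable sets and boxes are now taken in $A$. We first order nearby walls, as is done for periodic points in \cite{V1} and \cite{ABP}.

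Fix $\xi_0\in A$, put $x_0=b\xi_0$, and choose a connected neighbourhood $V_0$ of $x_0$ in $P(\xi_0)\cap B(x_0,r/4)$. Choose a small ball $D=B(x_0,\rho)$, and then a small compact neighbourhood $K$ of $\xi_0$ in its local stable set. For $\kappa\in K$, the set $P(\kappa)\cap B(x_0,2\rho)$ lies in the image of $V_0$ under stable holonomy, which is connected.

Let $\kappa,\kappa'\in K$. If $b\kappa=b\kappa'$, their cuts agree on $D$. Otherwise their walls are disjoint, so $P(\kappa')\cap B(x_0,2\rho)$ lies on one side of $\kappa$. If this side is $O^+(\kappa)$ we write $\kappa<\kappa'$. In that case each component of $O^-(\kappa)\cap B(x_0,2\rho)$ which meets $D$ misses $P(\kappa')$, and by Proposition \ref{cuts} a) it contains a point where $s_{\kappa'}<0$. Therefore
\[D\cap\bigl(O^-(\kappa)\cup P(\kappa)\bigr)\subset O^-(\kappa').\]
If the side is $O^-(\kappa)$, the same argument gives $\kappa'<\kappa$. So the cuts are nested in $D$, and $\kappa<\kappa'$ if and only if $s_\kappa(x_0)>s_{\kappa'}(x_0)$.

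For $\kappa<\kappa'$, the open set $D\cap O^+(\kappa)\cap O^-(\kappa')$ is called a \emph{slab}. It is thin, so by (E2) and (E3) each of its points $z$ is related by $\sim_s$ to a nearby point of $P(\kappa)\cup P(\kappa')$. By stable holonomy, for every $\zeta\in K$ there is a unique $\pi_\zeta(z)\in P(\zeta)$ with $\pi_\zeta(z)\sim_sz$. This point depends continuously on $(\zeta,z)$.

For close points $\kappa<\kappa'$ in a local stable set, put
\[I(\kappa,\kappa')=W^s(b\kappa,r/2)\cap O^+(\kappa)\cap O^-(\kappa').\]
Adding the points $b\kappa$ and $b\kappa'$ gives a compact set, whose diameter tends to $0$ with $d(\kappa,\kappa')$ by (E3). Since $g$ preserves sides on balls of uniform size, it preserves $<$, and $gI(\kappa,\kappa')=I(g\kappa,g\kappa')$. So $<$ and $I$ extend by iteration to the global stable sets of $A$. Define
\[U^+=\bigcup I(\kappa,\kappa'),\]
the union being over all pairs $\kappa<\kappa'$ in stable sets of attractors. This set is $g$-invariant. It is open, because it is a union of iterates of slabs. The forward $g$-orbit of each of its points converges to $\Lambda^u$. The sets $\Lambda^s$ and $U^-$ are defined in the same way from $f^{-1}$.

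\begin{Prop}\label{attr}
\begin{itemize}
\item[a)] The leaves of every attractor are planes.
\item[b)] For every wall $P$, the set $P\cap U^+$ is open in the unstable class containing $P$. In a slab, each $\pi_\zeta$ restricts to an open embedding of $P$.
\item[c)] The union $F_0$ of the sets $b(A)\setminus U^+$, over all attractors $A$, is finite.
\item[d)] If $\xi,\xi'$ lie in attractors and $b\xi=b\xi'\notin F_0$, then $\xi'\in\{\xi,\iota\xi\}$. The map $b$ is locally injective on each attractor.
\item[e)] The set $U^+$ meets every wall in a dense subset, and $U^+\cap\Lambda^s=\emptyset$.
\end{itemize}
\end{Prop}

\begin{proof}
a) Push forward by $b$ an ergodic measure of full support on $A$. The image is ergodic with infinite support, so it has no atoms. By invariance it vanishes on unstable sets. Boxes have positive measure, so $b(K)$ is uncountable. Hence there is $\kappa\in K$ whose cut is, in $D$, a limit of cuts of points of $K$ both from above and from below.

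Write $P$, $O^\pm$ for its wall and sides. Let $D'$ be a ball around a point of $P\cap D$, small enough to lie in a slab. Let $D''\subset D'$ be a concentric ball with $\pi_\kappa(\cl\,D'')\subset D'$, and let $C\subset D''\cap O^+$ be compact. For a suitable $\zeta>\kappa$ we have $C\subset O^+(\zeta)$ and $\pi_\zeta(D'')\subset D'$. The map equal to the identity on $O^+(\zeta)$ and to $\pi_\zeta$ elsewhere sends $D''$ continuously into $D'\cap O^+$ and fixes $C$. So $C$ is contractible in $D'\cap O^+$. The same holds for $O^-$.

By (H1), the map $H^i_c(P\cap D'')\to H^i_c(P\cap D')$ is therefore zero for $i\ne2$. For $i=2$ it has rank one and is detected by the two sides. Thus $P\cap D$ is a homology $2$-manifold, hence a surface. By stable holonomy, $P(\xi_0)$ is a surface near $x_0$. So the leaves of $A$ are surfaces. A compact subset of a leaf has a backward iterate inside a disc $V\times\{\kappa\}$ of a box, so it lies in an open disc of the leaf. Hence the leaves are planes.

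b) By iteration it is enough to consider a point $z\in P$ in a slab. Near $z$, the map $\pi_\zeta$ is injective on $W^u(z,r)$, with values in a surface. If it did not send neighbourhoods of $z$ in $P$ to neighbourhoods of $\pi_\zeta(z)$, then $z$ would have arbitrarily small open neighbourhoods in $P$ homeomorphic to proper closed subsets of an open disc. These have $H^2_c=0$, contrary to (W1). So $\pi_\zeta|_P$ is open, and injectivity forces $W^u(z,r)=P$ near $z$.

c) Fix a small $\varepsilon>0$. Call $\xi\in A$ \emph{high} if its $\varepsilon$-stable set contains no greater point. In a small box $V\times K$, with $K$ compact, $b$ sends all high points into one wall, that of a maximal element of $K$. If $\xi$ has no greater point in its global stable set, all its iterates are high, and (E4) leaves finitely many possibilities for $b\xi$. The same holds for smaller points. In all other cases $b\xi\in U^+$.

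d) If $L$ is the leaf of $\xi$, then $b(L)\setminus F_0$ is connected by a). It is open and closed in $W^u(b\xi)\setminus F_0$ by b) and Proposition \ref{smale}. So the leaves of $\xi$ and $\xi'$ have the same image, and $\xi,\xi'$ have the same walls at all times. A surface has only two local sides, so it determines its cut up to sign. This proves the first assertion. Two close points with the same image have cuts which agree near the centre, hence near points outside $F_0$, so they are equal.

e) Suppose that an open piece of some wall misses $U^+$. Pushing it forward, we see that the elements of $\C$ whose wall misses $U^+$ form a nonempty set. It is closed and invariant under $g_\sharp$. Its inverse limit is a closed invariant union of leaves, so it contains an attractor. This contradicts c).

Suppose now that $z\in\Lambda^s\cap I(\kappa,\kappa')$. After iteration, $I=I(\kappa,\kappa')$ is as small as we wish. Let $P\ni z$ be the wall of a stable cut of $B=B(z,r)$. The set $P\cap I$ is open in $P$ and closed in the simply connected set $B\setminus\{b\kappa,b\kappa'\}$. By (W2), its closure is the wall of a stable cut of $B$. One side of this cut lies in a very small ball, which contradicts Proposition \ref{cuts} a) for $f^{-1}$.
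\end{proof}

By d), the relation $<$ is a total order on each stable set of $A$. Moreover, \emph{the order interval between two close points of a local stable set is small}. For the part of the interval inside a local stable set of fixed size, this follows from compactness. Any other point of the interval enters such a set after finitely many iterations, and one comes back step by step using the uniform continuity of $g^{-1}$. In particular closed order intervals are compact. The proof of c) shows that there are finitely many \emph{extreme} points, that is, maxima or minima of stable sets. They are periodic.

The following description is modelled on that of Plykin \cite{Pl} for smooth attractors of codimension one. Being isolated from above in the stable set is a property of whole leaves, which we call \emph{upper leaves}. \emph{Lower leaves} are defined symmetrically. No leaf is both, since stable sets have no isolated points.

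A point $\xi$ of an upper leaf is either extreme or has a successor $\tau\xi$. By expansiveness and the remark on intervals, $g^{-n}\xi$ is high for all large $n$, if $\varepsilon$ is small. High points lie in finitely many leaves. So the upper leaves, and likewise the lower ones, are finite in number, and we may assume that $g$ preserves each of them.

An upper leaf $L$ then contains a unique fixed point $p$, which attracts $L$ under $g^{-1}$. The point $p$ is extreme, since a successor would be fixed and asymptotic to $p$. The other points of $L$ are not periodic, so they have successors. The map $\tau$ commutes with $g$, and boxes show that it is a local homeomorphism between leaves. Since $L\setminus\{p\}$ is connected, $\tau$ sends it into a single lower leaf $L'$, with fixed point $p'$. By symmetry, $\tau:L\setminus\{p\}\to L'\setminus\{p'\}$ is a homeomorphism. As it commutes with $g$, it extends to a homeomorphism $\tau:L\to L'$.

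\begin{Prop}\label{finite}
The set $\Lambda^u\setminus U^+$ is finite. If some attractor has an upper leaf, then $U^+\setminus\Lambda^u\neq\emptyset$.
\end{Prop}

\begin{proof}
Let $L$ be an upper leaf with fixed point $p$. For $y\in L\setminus\{p\}$ consider the compact set
\[G_y=\bigl(\Lambda^u\cap I(y,\tau y)\bigr)\cup\{by,b\tau y\}\subset U^+.\]
We first show that it is finite.

After iteration, $y$ and $\tau y$ lie in one box. Let $V$ be a small disc around $y$ in $L$ and let $S=\bigcup_{v\in V}I(v,\tau v)$. If $z=b\xi\in I(y,\tau y)$, then $P(\xi)$ is disjoint from $P(y)$ and $P(\tau y)$. So the projection $P(\xi)\cap S\to V$ is proper. By Proposition \ref{attr} b) it is an open embedding, hence a homeomorphism. Thus the sets $G_v$, $v\in V$, are filled by disjoint unstable graphs over $V$, which vary continuously since $\sim_u$ and $\sim_s$ are closed. Following these graphs, a path in $L\setminus\{p\}$ starting at $y$ has a unique lift starting at any given point of $G_y$.

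Choose a path $\beta_0$ in $L\setminus\{p\}$ from a point $y$ to $g^{-1}y$. Let $\beta$ be the infinite concatenation of the paths $g^{-n}\beta_0$, $n\ge0$. Replacing $\beta_0$ by a backward iterate, we may assume that all its lifts are unstable sets of diameter less than $r/10$. By (E1) and induction on the number of pieces, the lift $\ell_z$ of $\beta$ starting at $z\in G_y$ is unstable, of diameter at most $r/5$. Its tails are backward iterates of unstable sets, so it converges to a point $e(z)$, uniformly in $z$. The map $e$ is continuous. Its image is $g$-invariant, because $g^{-1}\beta$ is a tail of $\beta$.

Let $z_k\to z$ in $G_y$. Passing to a subsequence, choose $\xi_k\to\xi$ in $X$ over these points. The set of times at which $\ell_z$ lies in $P(\xi)$ is closed, and it is open by Proposition \ref{attr} b). So $\ell_z\subset P(\xi)$, and likewise $\ell_{z_k}\subset P(\xi_k)$. For $k$ large, consider the set of times $t$ at which the stable holonomy sends $\ell_z(t)$ to $\ell_{z_k}(t)$. It contains $0$ and is closed. It is also open, because $t\mapsto(\ell_z(t),\ell_{z_k}(t))$ is continuous in $R^s$. Hence $e(z_k)\sim_se(z)$. If moreover $e(z_k)=e(z)$, then $z_k\sim_uz$, so $z_k=z$.

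Therefore $e$ is locally injective and $e(G_y)$ is covered by finitely many stable sets. By (E4) for $f^{-1}$, the invariant set $e(G_y)$ is finite, and so is $G_y$. The open set $S$ then meets $\Lambda^u$ in finitely many graphs, which proves the second assertion.

We may assume that $g$ fixes the points of $e(G_y)$. Choose a compact set in $L\setminus\{p\}$ whose iterates cover $L\setminus\{p\}$, and let $C$ be the union of the sets $G_v$ over it. Then $C$ is a compact subset of the finite union of the classes $W^u(e)$, $e\in e(G_y)$.

Now let $x=b\xi\in\Lambda^u\setminus(U^+\cup F_0)$. By Proposition \ref{attr} e), $x$ is a limit of points $x_k\in P(\xi)\cap U^+$. Since the cuts in a box are nested, a point of $U^+$ lies either in the image of an attractor or in a set $I(v,\tau v)$. As $x\notin F_0$, we may assume that $x_k\in g^{n_k}(C)$ for one upper leaf $L$. So $x\in W^u(e)$ for some $e\in e(G_y)$. A bounded subsequence of $(n_k)$ would give $x\in U^+$. A subsequence tending to $+\infty$ would give $e\in C\subset U^+$, and again $x\in U^+$. So $n_k\to-\infty$ and $x=e$. There are finitely many such points.
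\end{proof}

This proves Theorem 2 a). We assume from now on that $g$ fixes every point of $F$, and write $W^s(F)$ for the union of their stable classes.

\subsection{Torus summands}

We use the standard facts on the prime decomposition found in \cite{He}, and the Poincar\'e conjecture \cite{MT}.

\begin{Prop}\label{tori}
Assertion b) of Theorem 2 holds. If $\Lambda^u$ and $\Lambda^s$ are both nonempty, then $M$ has at least two summands $\T^3$.
\end{Prop}

\begin{proof}
\emph{Step 1: closing the gaps.} Let $A$ be an attractor, and let $q:A\to\bar A$ be the quotient which identifies $y$ with $\tau y$ for every point $y$ of an upper leaf. Consider a box $V\times K$, with $V$ a disc and $K$ an order interval. The function $t(\kappa)=\mu\{\kappa'\in K:\kappa'<\kappa\}$ maps $K$ continuously onto an interval and identifies only consecutive points. So $(v,\kappa)\mapsto(v,t(\kappa))$ gives charts of $\bar A$. Around a pair of consecutive points we use a backward iterate of such a box. Around a pair $\{p,\tau p\}$ of extreme points we glue a box below $p$ to a box above $\tau p$ by means of $\tau$.

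These charts can be taken arbitrarily small, so $\bar A$ is Hausdorff. It is a closed connected $3$-manifold, and the changes of charts have locally the form $(v,t)\mapsto(\phi(v),t+{\rm const})$. Translation in $t$ defines a flow $\psi_t$ which permutes the horizontal leaves, and these are planes.

If $L$ is one of them, the map $L\times\R\to\bar A$, $(y,t)\mapsto\psi_t(y)$, is a covering. Indeed the preimage of a chart $V\times J$ is the disjoint union of the sets $\psi_{-t}(V)\times(t+J)$ with $\psi_{-t}(V)\subset L$. So $\bar A$ is aspherical, and the periods of $dt$ identify $\pi_1(\bar A)$ with the subgroup $\{t:\psi_tL=L\}$ of $\R$. Hence $\pi_1(\bar A)\cong\Z^3$.

\emph{Step 2: $\iota A\ne A$.} Orient each wall of $A$ so that short arcs from the negative side to the positive side have intersection number $+1$ with it. Stable holonomies are uniformly close to inclusions, so they preserve these orientations. So does $g$, and therefore so does $\tau$. Together with $dt$, this orients $\bar A$.

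Suppose that $\iota A=A$. By averaging we may assume that $\iota$ preserves $\mu$. It induces a homeomorphism of $\bar A$ which reverses both $dt$ and the orientation of the leaves, so has degree $1$. But it acts on $\pi_1(\bar A)=\Z^3$ by $-1$, so has degree $-1$. This is absurd. By Proposition \ref{attr} d), $b$ is therefore injective on $A\setminus b^{-1}(F_0)$.

\emph{Step 3: a cohomology class.} We adapt the construction of Ruelle and Sullivan \cite{RS}. Given $x\in M$, take disjoint boxes $V_i\times K_i$ around its finitely many preimages in $A$. On a small enough ball around $x$, put
\[u_x(z)=\sum_i\mu\{\kappa\in K_i:z\in O^+(\kappa)\}.\]
This function is continuous, since $z$ lies on at most one wall of each box. For $z'$ close to $z$, the difference $u_x(z')-u_x(z)$ is the signed measure of the local leaves which separate $z$ from $z'$, and does not depend on $x$. So the $u_x$ are local primitives of a class $\omega_A\in H^1(M;\R)$.

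Let $u$ be a local primitive of $\omega_{A'}$, where either $A'=A$ or $A'$ is an attractor associated with $f^{-1}$. We claim that, on $A$, the function $u\circ b$ is locally $t+{\rm const}$ in the first case and locally constant in the second. This is clear near the points which are not over $F_0$, by Step 2 and Proposition \ref{attr} e). In any small box $V\times K$, the set $b(V\times\{\kappa\})$ is connected and meets only finitely many of the walls which define $u$. So $u\circ b$ depends only on $\kappa$, and the claim follows at the remaining points.

\emph{Step 4: the summand.} Let $Q$ be obtained from $\bar A$ by removing small open balls around the images of the extreme points, so that $\pi_1(Q)=\Z^3$. The diameter of $g^n(q^{-1}(w))$ tends to $0$ uniformly for $w\in Q$. Using a partition of unity and a tubular neighbourhood of $M$ in a Euclidean space, we get for large $n$ continuous maps $j_n:Q\to M$ with
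\[\sup\{d(j_n(q\xi),b(g^n\xi)):\xi\in q^{-1}(Q)\}\longrightarrow0.\]
Subdivide a loop $\gamma$ of $Q$ finely, by points $q\xi_i$. For $n$ large, independently of $\gamma$, consecutive points $g^n\xi_i$, $g^n\xi_{i+1}$ lie in a common box where the claim of Step 3 holds. Summing the increments gives
\[\omega_A(j_n\gamma)=\lambda^{-n}\int_\gamma dt,\qquad\omega_{A'}(j_n\gamma)=0,\]
for every attractor $A'$ associated with $f^{-1}$. So $H=j_{n*}\pi_1(Q)$ is isomorphic to $\Z^3$, and $\omega_A$ is injective on it.

By Kurosh's theorem, $H$ lies, up to conjugacy, in the group of a prime summand $Y$. This summand is irreducible with infinite fundamental group, hence aspherical, and $\pi_1(Y)$ is torsion free. Since $H_3(H;\Z)\neq0$, the subgroup $H$ has finite index. The kernel of $\omega_A$ on $\pi_1(Y)$ meets $H$ trivially, so it is finite, hence trivial. Thus $\pi_1(Y)\cong\Z^3$ and $Y=\T^3$.

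If $A'$ is an attractor associated with $f^{-1}$, then $\omega_{A'}$ vanishes on $\pi_1(Y)$, while it is injective on the group of the torus summand given by $A'$. So these two summands are different.

\emph{Step 5: loops in $U^+$.} Keep one attractor from each pair $\{A,\iota A\}$; this does not change $U^+$. For $z\in I(\kappa,\kappa')$, put $h(z)=q\zeta$, where $\zeta\in[\kappa,\kappa']$ satisfies $z=b\zeta$ or $z\in I(\zeta,\tau\zeta)$. On a slab, and in the charts of Step 1, $h$ is given by the stable projection and by $z\mapsto\mu\{\zeta:z\in O^+(\zeta)\}$. So it is continuous there. It avoids the images of the extreme points.

These local definitions agree. Indeed, let $z\notin W^s(F)$, and let $\zeta_1,\zeta_2$ be given by two of them. Along a subsequence, $g^n\zeta_1$ and $g^n\zeta_2$ converge to points with the same image outside $F$, hence to the same point. By Proposition \ref{smale}, $\zeta_1$ and $\zeta_2$ lie in one stable set, and then $q\zeta_1=q\zeta_2$ because the cuts are nested. The complement of $W^s(F)$ is dense by Baire's theorem, so the definitions agree everywhere.

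Let $\gamma$ be a loop in $U^+$. Then $h\gamma$ lies in one of the sets $Q$, if the removed balls are small enough. For $n$ large, $g^n\gamma$ is uniformly close to $j_nh\gamma$, so it is freely homotopic into a torus summand. By Kurosh's theorem, $g_*$ permutes the conjugacy classes of the groups of the torus summands. So the same holds for $\gamma$.
\end{proof}

\subsection{The index in degrees one and two}

We now come to the argument inspired by \cite{LRS}: cohomology of a stable class in degree $2$ comes from stable walls, and cohomology in degree $1$ produces unstable walls. Write $W^s_*(x)=W^s(x)\setminus\Lambda^s$. By Proposition \ref{attr} b) for $f^{-1}$, the frontier of this open subset of $W^s(x)$ is contained in $F$.

\begin{Prop}\label{index}
For every $x\in M$:
\begin{itemize}
\item[a)] $H^0_c(W^s(x))=0$;
\item[b)] $H^i_c(W^s_*(x))=0$ for $i\ge2$;
\item[c)] $H^1_c(W^s(x))=0$, unless the $\omega$-limit set of $x$ under $f$ is contained in $\Lambda^u$.
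\end{itemize}
\end{Prop}

\begin{proof}
a) A nonempty compact open subset of $W^s(x)$ would have arbitrarily small forward iterates, contrary to (E2).

b) By (H2), only $i=2$ needs proof. Adding a finite set does not change $H^2_c$, so the composition
\[H^2_c(W^s_*(x))\to H^2_c(W^s(x))\to H^2_c(\cl\,W^s_*(x))\]
is an isomorphism, the closure being taken in $W^s(x)$. By $(*)$ and (W1), every point of $W^s_*(x)$ has a neighbourhood $V$ for which $H^2_c(V)\to H^2_c(W^s(x))$ is zero. By (H2), the first map of the composition is zero.

c) Choose $N$ such that $d(f^ky,f^kz)\le c$ for $|k|\le N$ implies $d(y,z)<r$. Choose $\delta<r/2$ such that $d(y,z)\le2\delta$ implies $d(f^ky,f^kz)<r$ for $|k|\le N$. A class $\alpha\in H^1_c(W^s(x))$ is represented by a map $\varphi:W^s(x)\to\R P^m$ equal to a base point $*$ outside a compact set. Replacing $x$ by an iterate, we may assume that this set lies in $W^s(x,\delta)$. Put $x_n=f^nx$ and
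\[C_n=\{y:d(f^ky,x_k)\le r\text{ for }0\le k\le n\},\qquad C=\bigcap_nC_n\supset W^s(x,2\delta).\]
Extend $\varphi|_C$ by $*$ on $M\setminus B(x,\delta)$, and then to a map $\bar\varphi$ defined on a neighbourhood of $C\cup(M\setminus B(x,\delta))$. This neighbourhood contains $C_n$ for $n$ large.

Define $\varphi_n$ on $B(x_n,2\delta)$ as $\bar\varphi\circ f^{-n}$ on $f^n(C_n)$ and as $*$ elsewhere. This map is continuous. Indeed, if $f^nw\in B(x_n,2\delta)$ is a frontier point of $f^n(C_n)$, then $d(f^kw,x_k)=r$ for some $k\le n$. The choices of $N$ and $\delta$ force $k<N$, hence $d(w,x)>2\delta$, and $\bar\varphi=*$ near $w$. Note also that $\varphi_n=\varphi\circ f^{-n}$ on $W^s(x_n,2\delta)$. Since the ball is simply connected, $\varphi_n$ has a lift $\tilde\varphi_n$ to $S^m$.

Suppose that $\omega(x)\not\subset\Lambda^u$. By $(*)$, some $z\in\omega(x)$ lies on the wall of no cut of $B(z,\delta)$. By (W1), for $\varepsilon$ small the compact set $\{y\sim_sz:\varepsilon\le d(y,z)\le3\varepsilon\}$ has a compact connected neighbourhood $\Sigma$ in $B(z,\delta)\setminus W^u(z,\delta)$. Take $n$ large with $x_n$ close to $z$. Then $\Sigma$ contains $\{y\sim_sx_n:\varepsilon\le d(y,x_n)\le3\varepsilon\}$. It is disjoint from $f^n(C_n)$, because the limit points of these sets are related to $z$ by $\sim_u$. So $\tilde\varphi_n$ is constant on $\Sigma$.

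Moreover $\varphi\circ f^{-n}=*$ outside $W^s(x_n,\varepsilon)$. Therefore the restriction of $\tilde\varphi_n$ to $W^s(x_n,2\varepsilon)$ extends by a constant to a lift of $\varphi\circ f^{-n}$ on all of $W^s(x_n)$. This lift is constant outside a compact set, which means that $\alpha=0$.
\end{proof}

The stable classes of the points of $F$ need a separate treatment, because $\Lambda^u$ and $\Lambda^s$ may touch at these points. We use the description of degree one by exit directions, as in \cite{HLR}.

\begin{Prop}\label{whisker}
Let $p\in F$. If $y\in W^s(p,r)\setminus(\Lambda^s\cup\{p\})$ is close enough to $p$, then $y$ has a neighbourhood in $M$ contained in $U^+\cup W^s(p,r)$.
\end{Prop}

\begin{proof}
The set $L^u=(W^u(p)\cap\Lambda^u)\setminus\{p\}$ is $g$-invariant and lies in $U^+$. By Proposition \ref{attr} b), it is open and closed in $W^u(p)\setminus\{p\}$. Define $L^s$ likewise.

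Let $D$ be a small closed ball around $p$, and choose $\rho$ such that $\cl\,B(p,\rho)$ and its image under $g$ lie in the interior of $D$. Let $C=\bigcap_{n\ge0}g^n(D)\subset W^u(p,r)$. Choose a continuous function $\theta$ on $M$ equal to $-d(\cdot,p)$ on $C\cap L^u$ and to $d(\cdot,p)$ on $C\setminus L^u$. Call $k$ an \emph{exit time} of $z$ if $z,\dots,g^kz\in D$ and $d(g^kz,p)\ge\rho$.

As $z\to p$, its exit times tend to infinity, and the corresponding points $g^kz$ approach $C\setminus B(p,\rho)$. By expansiveness, the difference between two exit times of $z$ stays bounded. Since $L^u$ is invariant, it follows that for $z$ close to $p$ the numbers $\theta(g^kz)$ are nonzero and have the same sign $\chi^+(z)$ at all exit times. It also follows that $\chi^+(z)=-1$ implies $z\in U^+$.

If $z\notin W^s(p,r)$, the first $k$ with $d(g^kz,p)>\rho$ exists, and is an exit time for all points near $z$. So, near $p$, the function $\chi^+$ is defined and locally constant off $W^s(p,r)$, and $\chi^+\circ g=\chi^+$. By $(*)$, its jump set lies in $L^s\cup\{p\}$ near $p$. On $W^u(p,r)\setminus\{p\}$, it equals $-1$ exactly on $L^u$.

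Symmetrically we get a function $\chi^-$, with jump set in $L^u\cup\{p\}$, which on $W^s(p,r)\setminus\{p\}$ equals $-1$ exactly on $L^s$. Extend both functions to the complements of their jump sets, in a small ball $D'$ around $p$.

Near a point other than $p$ where one of the functions jumps, the other equals $-1$. Hence $\{\chi^+=\chi^-=1\}$ is open and closed in the connected set $D'\setminus\{p\}$. It is not everything, because $p\in\Lambda^u\cup\Lambda^s$ lies on a wall. So it is empty. At $y$ neither function jumps and $\chi^-(y)=1$. Thus $\chi^+=-1$ near $y$, which gives the result.
\end{proof}

\subsection{Proof of Theorem 2}

Assertions a) and b) have been proved. For c), put
\[\Omega=M\setminus(\Lambda^s\cup F),\quad Z=\Omega\setminus U^+,\quad Z_1=Z\cap W^s(F),\quad Z_0=Z\setminus Z_1.\]
A tilde denotes the preimage in the universal cover $\tilde M$. The space $\tilde R^s$ is defined from a lift of $f$ as in \S1.1. Its fibres project homeomorphically onto the stable classes of $f$.

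By Proposition \ref{whisker} and invariance, $Z_1$ is open in $Z$, and its topology is that of the disjoint union of the subspaces $Z\cap W^s(p)$ of the classes $W^s(p)$, $p\in F$. Each of them is closed in $W^s_*(p)\setminus\{p\}$. By Proposition \ref{index} b) and (H2), it has $H^2_c=H^3_c=0$. The set $\tilde Z_1$ is a disjoint union of copies of these spaces, so
\[H^2_c(\tilde Z_1)=H^3_c(\tilde Z_1)=0.\]

Let $x\in Z_0$. Its $\omega$-limit set under $g$ misses the invariant open set $U^+$. If it were contained in $\Lambda^u$, it would lie in $F$, and $x$ would belong to $W^s(F)$. So it is not contained in $\Lambda^u$. It follows that $W^s(x)$ misses $U^+$, and hence that $W^s(x)\cap Z_0=W^s_*(x)$. This set is open and closed in $W^s(x)$, so by Proposition \ref{index} all its groups $H^i_c$ vanish.

Consider the locally compact space $\tilde R^s\cap(\tilde Z_0\times\tilde Z_0)$. We have just seen that the fibres of its first projection have $H^*_c=0$. The involution $(x,y)\mapsto(y,x)$ has fixed set $\tilde Z_0$. By (H3),
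\[H^*_c(\tilde Z_0)=0.\]
The exact sequence of the pair $(\tilde Z,\tilde Z_0)$ now gives $H^2_c(\tilde Z)=H^3_c(\tilde Z)=0$. By (H1), $H_i(\tilde\Omega,\tilde\Omega\cap\tilde U^+)=0$ for $i=0,1$. So every component of $\tilde\Omega$ meets $\tilde U^+$ in a nonempty connected set.

A loop in $\Omega$ can thus be based at a point of $U^+$, and the endpoints of its lift are then joined by a path in $\tilde U^+$. This proves c).

For d), the case where both sets are nonempty is in Proposition \ref{tori}. Suppose, say, that $\Lambda^s=\emptyset$. Then $U^-=\emptyset$, so c) gives $\Lambda^u\cup F=M$, that is, $\Lambda^u=M$. Let $A$ be an attractor. By Proposition \ref{finite} it has no upper leaf, so $A=\bar A$ is a closed $3$-manifold with fundamental group $\Z^3$.

The locally injective map $b:A\to M$ is a covering, by invariance of domain. It is injective outside a finite set, so it is a homeomorphism. Thus $M=\T^3$, and $(M,g)$ is a Smale space. Equivalently, $g$, and hence $f$, has the shadowing property \cite{Om}. By a theorem of Hiraide \cite{H2}, an expansive homeomorphism of a torus with the shadowing property is conjugate to a hyperbolic automorphism. \qed

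\subsection{Proof of Theorem 1}

In view of Theorem 2 d), it remains to exclude a prime summand $Y\neq S^3$ different from $\T^3$ and $S^1\times S^2$. We use a classical argument on Lusternik--Schnirelmann category (see \cite{GG}).

The group $G=\pi_1(Y)$ is nontrivial. If it is infinite, then $Y$ is aspherical. If it is finite, then $H_3(G;\Z)=\Z/|G|$ is generated by the class of $Y$. In both cases the composition of the collapsing map $M\to Y$ with $Y\to BG$ is nonzero on $H_3(M;\Z)$.

By Theorem 2 a), $M$ is covered by three open sets: $M\setminus(\Lambda^s\cup F)$, the set $U^-$, and a union of disjoint balls around the points of $F$. The homomorphism $\pi_1(M)\to G$ kills the groups of the torus summands. By Theorem 2 b) and c), it kills every loop contained in one of the three sets. So the associated principal $G$-cover is trivial over each of them. Its classifying map therefore factors, up to homotopy, through the quotient by $G$ of the join $G*G*G$. This is a complex of dimension $2$, so the map is zero on $H_3(M;\Z)$, a contradiction. \qed

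\section{Proof of Theorem 3.}

Let $f_0$ be the expansive diffeomorphism of $M_0=\T^3\#\T^3$ given in \cite{FR}. The group $\pi_1(M_0)$ has finitely many subgroups of each finite index, so a power of $f_0$ lifts to any given finite cover of $M_0$. Such a lift is expans ive.

Write $M_0$ as the union of two punctured tori along a sphere, and put $d=k+l-1$. Take a connected cover of degree $d$ of the first piece. Take $k-1$ connected covers of the second piece, of degrees $l+1,1,\dots,1$. All these covers are tori with some balls removed, and each of the two families has $d$ boundary spheres. Gluing the spheres in pairs gives a connected cover of $M_0$. The graph of the gluing has $k$ vertices and $d$ edges, so its first Betti number is $l$. The cover is therefore the connected sum of $k$ tori and $l$ copies of $S^1\times S^2$. \qed

\begin{Cor}
A closed connected orientable $3$-manifold carries an expansive homeomorphism if and only if it is $\T^3$ or a finite cover of $\T^3\#\T^3$.
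\end{Cor}

{\bf Remark 1.} In case ii) of Theorem 1, every attractor has an upper leaf; otherwise the end of \S2.6 would give $M=\T^3$. By Proposition \ref{finite}, the open set $U^+\setminus\Lambda^u$ is then nonempty, and none of its points is recurrent. So $f$ has wandering points. Thus the theorem of \cite{V2} holds without smoothness.

\medskip
{\bf Remark 2.} In case ii) we classify the manifolds but not the maps, which by \cite{Ar} can have stable sets that are not locally connected. If $M$ is not orientable, Theorem 1 applies to its orientation cover, but we have not determined which quotients occur.

\end{document}
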